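\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restated}{Theorem \ref{comparison}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Sp}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Dimension comparison along submanifolds]{Dimension comparison along submanifolds and Gromov's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Carnot--Carath\'eodory Hausdorff dimension of subsets of a submanifold in an equiregular sub-Riemannian manifold of step $s$. We compare it with the Euclidean dimension, using only the weights tangent to the submanifold. It follows that Gromov's dimension formula holds for every submanifold of class $C^{s-1,1}$, and that the points of non-maximal degree are negligible, which answers a question of Magnani and Vittone. We also obtain an exact area formula. For every $s\geq2$ and $\alpha<1$, all three conclusions fail in the class $C^{s-1,\alpha}$.
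\end{abstract}

\maketitle

\section{Introduction}

The computation of Hausdorff dimension in sub-Riemannian geometry begins with J.~Mitchell's 1985 paper \cite{Mitchell}, where the dimension of an equiregular manifold was shown to be the sum of its weights. In \cite[\S0.6]{Gromov}, M.~Gromov turned to subsets. He put forward a formula for the dimension of a smooth submanifold, and asked how the sub-Riemannian and Euclidean dimensions of a set are related. The second question was answered in the first Heisenberg group by Balogh, Rickly and Serra Cassano \cite{BRSC}, and in all Carnot groups by Balogh, Tyson and Warhurst \cite{BTW}. With $a_+=\max\{a,0\}$, their result can be written as follows.

\begin{theorem}[Dimension comparison principle]\label{BTW}
Let $A$ be a nonempty subset of a Carnot group of step $s$ with weights $w_1,\dots,w_n$, and let $t=\dim_EA$. Then for $\ell=1,\dots,s$,
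\[ \ell t-\sum_{a=1}^n(\ell-w_a)_+\ \leq\ \dim_{cc}A\ \leq\ \ell t+\sum_{a=1}^n(w_a-\ell)_+ . \]
The bounds obtained by optimizing in $\ell$ are sharp.
\end{theorem}

This theorem does not see the position of a submanifold relative to the horizontal distribution, and so it does not give Gromov's formula. In this paper we prove a comparison principle which does, and we deduce the formula from it.

Let $M$ be a smooth connected $n$-manifold with a smooth bracket generating distribution $\D$, carrying a smooth inner product, and let $d_{cc}$ be the Carnot--Carath\'eodory distance. Let $\D^j$ be spanned by the brackets of length at most $j$, with $\D^0=\{0\}$. We assume that $M$ is \emph{equiregular}, meaning that each $\D^j$ has constant rank. The \emph{step} is the least $s$ with $\D^s=TM$, and we assume $s\geq2$. The \emph{weights} $w_1\leq\dots\leq w_n$ list each $j$ exactly $\rank\D^j-\rank\D^{j-1}$ times. We fix a Riemannian metric on $M$. The word ``Euclidean'' and the subscript $E$ refer to this metric, or to the usual one on a Euclidean space. We write $\Ha^\sigma$ and $\Sp^\sigma$ for the Hausdorff and spherical measures of $d_{cc}$, built from $(\diam F)^\sigma$ for closed sets $F$ and from $(2r)^\sigma$ for closed balls $B(p,r)$, respectively.

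Let $S\subset M$ be an embedded $C^1$ submanifold of dimension $k\geq1$. The \emph{type} of $x\in S$ is $\kappa(x)=(\kappa_1,\dots,\kappa_k)$, where
\[ \kappa_i=\min\{j:\dim(T_xS\cap\D^j_x)\geq i\}. \]
The \emph{degree} of $x$ is $\deg x=\kappa_1+\dots+\kappa_k$. We put
\[ \deg S=\max_{x\in S}\deg x,\qquad S^*=\{x\in S:\deg x=\deg S\}. \]
Gromov's formula \cite[\S0.6.B]{Gromov} is the identity
\begin{equation}\label{gromov}
\dim_{cc}S=\deg S .
\end{equation}
For smooth submanifolds of constant type it follows from the ball-box theorem (see \cite{GJ}), and real analytic submanifolds can be stratified into pieces of this kind. In general the difficulty lies in $S\setminus S^*$, which may be a wild closed set even when $S$ is $C^\infty$. The same set obstructs the computation of the measure of $S$. Magnani and Vittone \cite{MV} found the blow-up of a $C^{1,1}$ submanifold of a Carnot group at each point of $S^*$. This determines the measure on $S$ up to bounded factors, provided that
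\begin{equation}\label{negligible}
\Ha^{\deg S}(S\setminus S^*)=0 .
\end{equation}
They left the validity of \eqref{negligible} open; see also \cite{LDM,MTV,Mag19}.

For real $\beta>1$ write $\beta=m+\alpha$, with $m$ an integer and $0<\alpha\leq1$. We say that $S$ is of \emph{class $\beta$} if it is locally $C^{m,\alpha}$. Thus class $s$ means $C^{s-1,1}$. Our comparison principle is the following.

\begin{theorem}\label{comparison}
Let $A$ be a nonempty set of points of type $\kappa$ in a $C^1$ submanifold $S$, and let $t=\dim_EA$. Then
\begin{equation}\label{lower}
\dim_{cc}A\geq\ell t-\sum_{i=1}^k(\ell-\kappa_i)_+\qquad\text{for all }\ell>0 .
\end{equation}
If $S$ is of class $\beta$, then
\begin{equation}\label{upper}
\dim_{cc}A\leq\ell t+\sum_{i=1}^k(\kappa_i-\ell)_+\qquad\text{for all }\ell\geq s/\beta .
\end{equation}
The range $\ell\geq s/\beta$ cannot be enlarged when $\beta\in(1,s)$ is not an integer.
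\end{theorem}

Taking for $S$ a whole Carnot group recovers the inequalities of Theorem~\ref{BTW}.

The strategy has a parallel in the work of Harris, Huynh and Rom\'an-Garc\'ia \cite{HHR} on right coset projections in the Heisenberg group. They pass to pieces of a set on which a transversality condition holds, observe that their metric behaves there like the Euclidean one, argue with Euclidean projections, and return by dimension comparison. We work separately at each scale $r$. The submanifold is cut into pieces on which the rescaled tangent planes are transversal to the kernel of one linear projection. On such a piece, the number of disjoint $r$-balls is bounded by a Euclidean area. In \cite{HHR} the part where transversality fails can be discarded, whereas here it must be counted too. For this we use Yomdin's method of polynomial approximation \cite{Yomdin,YC}, which makes the boundaries of the pieces semialgebraic and permits an induction on their dimension.

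To state the consequences we need some more notation. The orthogonal layers $\D^j_x\cap(\D_x^{j-1})^\perp$ identify $T_xM$ with the tangent group $\G_x$, in exponential coordinates. This group carries a homogeneous distance $d_x$. The \emph{homogeneous tangent space} $P_x\subset\G_x$ is the sum over $j$ of the projections of $T_xS\cap\D^j_x$ to the $j$th layer. It has dimension $k$, and we denote its Lebesgue measure by $|\cdot|$. Put
\begin{align*}
c_{\Ha}(x)&=\sup\{|F|:F\subset P_x\text{ closed},\ \diam_{d_x}F\leq1\},\\
c_{\Sp}(x)&=\sup_{z\in\G_x}|P_x\cap B_{d_x}(z,1/2)| .
\end{align*}
The layers also grade the $k$-vectors. Let $\tau^N(x)$ be the component of weight $N$ of a unit tangent $k$-vector $\tau(x)$ of $S$, and let $\vol$ be the Riemannian volume of $S$.

\begin{theorem}\label{main}
Let $S$ be a $k$-dimensional submanifold of class $\beta>\frac{sk}{k+1}$, for instance of class $C^{s-1,1}$, and let $N=\deg S$. Then \eqref{gromov} and \eqref{negligible} hold, and for every Borel set $A\subset S$,
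\begin{equation}\label{area}
\Ha^N(A)=\int_{A\cap S^*}\frac{|\tau^N|}{c_{\Ha}}\,d\vol,\qquad
\Sp^N(A)=\int_{A\cap S^*}\frac{|\tau^N|}{c_{\Sp}}\,d\vol .
\end{equation}
If $1<\beta<\frac{sk}{k+s-1}$, then some Carnot group of step $s$ contains a $k$-dimensional submanifold of class $\beta$ for which \eqref{gromov}, \eqref{negligible} and \eqref{area} all fail.
\end{theorem}

Both thresholds tend to $s$ as $k\to\infty$. Hence $C^{s-1,1}$ is exactly the H\"older regularity which works for all submanifolds in step $s$. For $s=2$ the two thresholds agree for every $k$. The results also hold in a graded nilpotent group with any homogeneous distance.

Previously, \eqref{negligible} was known in the following cases:
\begin{itemize}
\item $C^1$ hypersurfaces of Heisenberg groups \cite{Balogh}, and more generally $C^1$ submanifolds of Carnot groups whose degree is the largest possible for their dimension \cite{Mag06,MTV};
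\item $C^1$ curves \cite{KM};
\item $C^{1,1}$ submanifolds of groups of step two \cite{Mag10} and of the Engel group \cite{LDM}.
\end{itemize}
Several of these special results need less regularity than Theorem~\ref{main}. To our knowledge, however, \eqref{gromov} and \eqref{negligible} had not been proved for general $C^\infty$ submanifolds of Carnot groups of step three or more. Formulas of the form \eqref{area} are due to Magnani \cite{Mag19} for several classes of submanifolds. On $S^*$ we prove \eqref{area} for all $C^1$ submanifolds (Theorem~\ref{C1area}), which has been obtained in the Engel group by Corni and Magnani \cite{CM}.

\section{Submanifolds in rescaled charts}\label{setup}

In this section we first recall the charts in which a small ball has unit size. We then describe the tangent planes of $S$ in these charts, and finally list the facts on semialgebraic sets that will be needed.

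\subsection{The rescaled charts}
All questions are local. We therefore fix an open set with a smooth orthonormal frame $X_1,\dots,X_n$, where $X_a$ lies in the layer of index $w_a$, and a compact subset $K$ of this open set. For a tangent vector $v=\sum v_aX_a$, write $\Theta v=(v_1,\dots,v_n)\in\R^n$. This identifies each $\G_p$ with $\R^n$. Put
\[ \delta_r(z)=(r^{w_1}z_1,\dots,r^{w_n}z_n),\qquad
\Psi_p(z)=\exp\Big(\sum_az_aX_a\Big)(p),\qquad \Psi_{p,r}=\Psi_p\circ\delta_r . \]
Let $T_{p,r}(z)$ be the matrix whose $a$th column is the pullback of $r^{w_a}X_a$ by $\Psi_{p,r}$. Then $T_{p,r}(0)=I$, and for $v$ tangent to $M$ at $\Psi_{p,r}(z)$,
\begin{equation}\label{chain}
D\Psi_{p,r}^{-1}\,v=T_{p,r}(z)\,\delta_{1/r}\Theta v .
\end{equation}
Let $U_R$ be the open Euclidean ball of radius $R$ about $0\in\R^n$. We use the following standard forms of the ball-box theorem and of nilpotent approximation; see \cite{NSW,Bellaiche,Jean}.

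\begin{enumerate}[(F1)]
\item For each $R$, the map $\Psi_{p,r}$ is a diffeomorphism on $U_R$ for all $p\in K$ and all small $r$. As $r\to0$, $T_{p,r}\to T_p$ in $C^1(U_R)$, uniformly for $p\in K$. Here $T_p(z)$ is the differential at $0$ of left translation by $z$ in $\G_p$, and it depends smoothly on $(p,z)$.
\item There is $C_0$ such that, for $p\in K$ and small $r$,
\[ \Psi_{p,r}(U_1)\subset B(p,C_0r),\qquad B(p,r)\subset\Psi_{p,r}(U_{C_0}). \]
\item For each $p$, $r^{-1}d_{cc}(\Psi_{p,r}(z),\Psi_{p,r}(z'))\to d_p(z,z')$ as $r\to0$, uniformly on bounded sets.
\end{enumerate}

Fix $r_0\leq1$ so that for $r\leq r_0$ the inclusions in (F2) hold, and the $\Psi_{p,r}$ are diffeomorphisms on $U_1$ with $T_{p,r}$ uniformly Lipschitz there. Nothing about the distance is used beyond (F1)--(F3). These facts are immediate in a graded group with a homogeneous distance and a left invariant frame.

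\subsection{The homogeneous tangent space}
We list singular values in increasing order, $\sigma_1\leq\dots\leq\sigma_k$.

\begin{lemma}\label{linear}
Let $x\in S$ have type $\kappa$, and let $\pi$ be the orthogonal projection onto $P_x$.
\begin{enumerate}[(i)]
\item For $r\leq1$, the restriction of $\delta_{1/r}\Theta$ to $T_xS$ satisfies $\sigma_i\leq r^{-\kappa_i}$.
\item The map $\pi$ commutes with $\delta_r$, and $\delta_r|_{P_x}$ has eigenvalues $r^{\kappa_i}$. The map $\pi\Theta:T_xS\to P_x$ has Jacobian $|\tau^{\deg x}(x)|>0$.
\item The set $S^*$ is open in $S$. If $x\in S^*$, then $\delta_{1/r}\Theta(T_qS)\to P_x$ as $r\to0$ and $q\to x$ in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $T_xS\cap\D_x^{\kappa_i}$ has dimension at least $i$, and $\delta_{1/r}\Theta$ has norm at most $r^{-\kappa_i}$ on it. So (i) follows from the min-max principle.

Choose a basis $v_1,\dots,v_k$ of $T_xS$ with $v_i\in\D_x^{\kappa_i}$, and let $\hat v_i$ be the component of $\Theta v_i$ in the layer $\kappa_i$. The $\hat v_i$ form a basis of $P_x$, which gives the first sentence of (ii). Since $\tau$ is a multiple of $v_1\wedge\dots\wedge v_k$, its component $\tau^{\deg x}$ is a nonzero multiple of $\hat v_1\wedge\dots\wedge\hat v_k$. The Jacobian of $\pi\Theta$ is the absolute value of the inner product of $\tau$ with a unit $k$-vector of $P_x$, and so it equals $|\tau^{\deg x}|$.

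For (iii), note that
\[ \deg q=\sum_{j=0}^{s-1}\big(k-\dim(T_qS\cap\D_q^j)\big), \]
and that each dimension here is upper semicontinuous in $q$. Near a point of maximal degree all these dimensions are therefore constant. Hence $S^*$ is open, and the $v_i$ extend to continuous tangent fields with $v_i(q)\in\D_q^{\kappa_i}$. Then $r^{\kappa_i}\delta_{1/r}\Theta v_i(q)\to\hat v_i$ as $(q,r)\to(x,0)$.
\end{proof}

By (ii), the part of $S$ near $x$ is the image under $\Psi_x$ of the graph of a $C^1$ map $f$ from a neighbourhood of $0$ in $P_x$ to $P_x^\perp$, with $f(0)=0$. We call $\pi\circ\Psi_x^{-1}$ the \emph{graph chart} at $x$. It is bi-Lipschitz near $x$ for the Euclidean metrics.

\subsection{Semialgebraic sets}
A semialgebraic set has \emph{complexity} at most $b$ if it is described by sign conditions on at most $b$ polynomials of degree at most $b$. We need three classical facts; see \cite{vdD} and \cite[Chapters 4 and 5]{YC}.

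\begin{enumerate}[(S1)]
\item A set defined by a fixed first order formula, from sets of bounded complexity and polynomials of bounded degree, has bounded complexity. The bound does not depend on the coefficients.
\item Let $Y$ be semialgebraic of dimension $i$. Then $\dim(\overline Y\setminus Y)<i$. If $Y_{\mathrm{reg}}$ is the set of points of $Y$ near which $Y$ is an $i$-dimensional $C^1$ submanifold, then $\dim(Y\setminus Y_{\mathrm{reg}})<i$. The set $Y_{\mathrm{reg}}$ and its tangent bundle are defined from $Y$ by first order formulas.
\item If $Y\subset[0,1]^k$ has dimension at most $i$ and complexity at most $b$, then $\Ha^i_E(Y)\leq C(b,k)$.
\end{enumerate}

\section{Dimension comparison along submanifolds}\label{seccomparison}

The first lemma covers sub-Riemannian balls by Euclidean ones, and it will give \eqref{lower}. The following three go in the opposite direction.

\begin{lemma}\label{easy}
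Let $x\in S$ have type $\kappa$, and let $\ell>0$. There is $C(x)$ such that for $r\leq1/C(x)$, the set $S\cap B(x,r)$ can be covered by $C(x)\,r^{-\sum_i(\ell-\kappa_i)_+}$ Euclidean balls of radius $r^\ell$.
\end{lemma}

\begin{proof}
By (F2) and Lemma~\ref{linear}(ii), the graph chart maps $S\cap B(x,r)$ into a box with sides $2C_0r^{\kappa_i}$. This box is covered by $\lesssim\prod_i\max\{1,r^{\kappa_i-\ell}\}$ cubes of side comparable to $r^\ell$, and the chart is bi-Lipschitz.
\end{proof}

The next two lemmas share a setting. Put $\gamma=2^{-n-k}$ and $\epsilon=\gamma/6$. Let $0<r\leq r_0$, and let $\psi$ be a $C^1$ map from a neighbourhood of $[0,1]^k$ to $M$, with $\psi([0,1]^k)\subset K$. Let
\[ L(u)=\delta_{1/r}\Theta D\psi(u), \]
an $n\times k$ matrix. Assume there is a matrix $R(u)$ of polynomials of degree at most $m$ such that
\begin{equation}\label{approx}
\|L(u)-R(u)\|\leq\epsilon\qquad\text{for all }u\in[0,1]^k .
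\end{equation}
Define $W(u):\R^k\to\R^{n+k}$ by $W(u)v=(R(u)v,v)$, and let $J_W=\det(W^TW)^{1/2}$. All singular values of $W$ are at least $1$. Consequently the Jacobian of the restriction of $W(u)$ to any subspace is at most $J_W(u)$. The constants in both lemmas depend only on $k$, $m$, $K$ and the frame.

\begin{lemma}\label{projection}
Let $Y\subset[0,1]^k$ be a $C^1$ submanifold of $\R^k$ of dimension $i\geq1$, on which $J_W\leq J$. Suppose that a coordinate projection $\Pi:\R^{n+k}\to\R^i$ satisfies
\begin{equation}\label{transversal}
|\Pi W(u)v|>\gamma|W(u)v|\qquad\text{for all }v\in T_uY\setminus\{0\},
\end{equation}
at every $u\in Y$. If $u_0\in Y$ and the ball $B=B(\psi(u_0),C_0r)$ does not meet $\psi(\overline Y\setminus Y)$, then
\[ \Ha^i_E\big(Y\cap\psi^{-1}(B)\big)\gtrsim1/J . \]
\end{lemma}

\begin{proof}
Let $p=\psi(u_0)$. By (F1) there is $\eta\in(0,1)$, independent of $p$ and $r$, with $\|T_{p,r}-I\|\leq\epsilon$ on $U_\eta$. The set
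\[ O=\{u\in Y:\psi(u)\in\Psi_{p,r}(U_\eta)\} \]
is open in $Y$, and it lies in $\psi^{-1}(B)$ by (F2). Define $G:O\to\R^{n+k}$ by
\[ G(u)=\big(\Psi_{p,r}^{-1}(\psi(u)),\,u-u_0\big). \]
For $v\in T_uY$, \eqref{chain} gives $DG\,v=(T_{p,r}Lv,v)$. Hence by \eqref{approx},
\[ |DG\,v-Wv|\leq\epsilon|Lv|+\epsilon|v|\leq3\epsilon|Wv|=\tfrac\gamma2|Wv| . \]
Together with \eqref{transversal}, this shows that
\begin{equation}\label{DG}
|DG\,v|\leq2|Wv|,\qquad|\Pi DG\,v|\geq\tfrac\gamma4|DG\,v| .
\end{equation}
In particular $\Pi G:O\to\R^i$ is a local diffeomorphism, with Jacobian at most $2^iJ$.

We claim that $\Pi G(O)$ contains every $y$ with $|y|<\gamma\eta/4$. Lift the segment $\theta\mapsto\theta y$ to a path $u(\theta)$ in $O$ starting at $u_0$, and suppose that the lift exists on $[0,\theta_*)$, where $\theta_*\leq1$. By \eqref{DG}, the path $G(u(\theta))$ starts at $0$ and has speed at most $4|y|/\gamma<\eta$. Since $u-u_0$ is a component of $G$, the path $u(\theta)$ has a limit $u_*\in\overline Y$ at $\theta_*$, and $\psi(u_*)\in\Psi_{p,r}(U_\eta)\subset B$. The hypothesis on $B$ forces $u_*\in Y$, so $u_*\in O$. Thus the lift extends to $\theta_*$ and beyond, which proves the claim.

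The Euclidean area formula now gives $(\gamma\eta)^i\lesssim J\,\Ha^i_E(O)$.
\end{proof}

\begin{lemma}\label{covering}
Let $J\geq1$, and let $A\subset[0,1]^k$ be a set on which
\[ \prod_{i=1}^k\max\{1,\sigma_i(L(u))\}\leq J . \]
Then $\psi(A)$ can be covered by $\lesssim J$ balls of radius $(k+1)C_0r$.
\end{lemma}

\begin{proof}
The singular values of $W$ are $(1+\sigma_i(R)^2)^{1/2}\leq3\max\{1,\sigma_i(L)\}$. Hence $A$ is contained in
\[ Z=\{u\in[0,1]^k:J_W(u)\leq3^kJ\}, \]
a compact semialgebraic set whose complexity is bounded in terms of $k$ and $m$. It therefore suffices to prove the following statement for $i=0,\dots,k$.

\smallskip
\emph{If $Y\subset Z$ is compact and semialgebraic, of dimension at most $i$ and complexity at most $b$, then $\psi(Y)$ can be covered by $\lesssim_bJ$ balls of radius $(i+1)C_0r$.}
\smallskip

For $i=0$ this follows from (S3). Assume it for $i-1$, and let $\dim Y=i$. For each coordinate projection $\Pi:\R^{n+k}\to\R^i$, let $Y_\Pi$ be the set of $u\in Y_{\mathrm{reg}}$ at which \eqref{transversal} holds. It is open in $Y_{\mathrm{reg}}$.

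These sets cover $Y_{\mathrm{reg}}$. Indeed, by the Cauchy--Binet formula some $\Pi$ has Jacobian at least $\binom{n+k}{i}^{-1/2}>\gamma$ on the $i$-plane $W(u)T_uY$. Since $\Pi$ has norm $1$, its least singular value on that plane also exceeds $\gamma$.

Let $Y'$ be the closure of
\[ (Y\setminus Y_{\mathrm{reg}})\cup\bigcup_\Pi\big(\overline{Y_\Pi}\setminus Y_\Pi\big). \]
By (S1) and (S2), $Y'$ is a compact semialgebraic subset of $Y$, of dimension less than $i$ and of bounded complexity. The inductive hypothesis shows that the points within distance $C_0r$ of $\psi(Y')$ are covered by $\lesssim_bJ$ balls of radius $(i+1)C_0r$.

Among the remaining points of $\psi(Y)$, choose a maximal family $\psi(u_1),\dots,\psi(u_h)$ with mutual distances greater than $2C_0r$. The balls $B(\psi(u_j),C_0r)$ are disjoint and do not meet $\psi(Y')$. Each $u_j$ lies in some $Y_\Pi$, and Lemma~\ref{projection} applies to this $Y_\Pi$. Summing over $j$ and using (S3),
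\[ h/J\lesssim\Ha^i_E(Y)\lesssim_b1 . \]
The balls $B(\psi(u_j),2C_0r)$ cover the remaining points, and this completes the induction.
\end{proof}

Write $S_\kappa$ for the set of points of $S$ of type $\kappa$, and put
\[ e(\kappa,\ell)=\sum_{i=1}^k(\kappa_i-\ell)_+ . \]

\begin{lemma}\label{taylor}
Let $\varphi$ be a local parametrization of $S$ of class $\beta$, and let $Q_0$ be a closed cube in its domain with $\varphi(Q_0)\subset K$. Let $\ell\geq s/\beta$. There is $c>0$ such that for every $r\leq r_0$ and every cube $Q\subset Q_0$ of side $\rho=cr^\ell$, the set $S_\kappa\cap\varphi(Q)$ can be covered by $\lesssim r^{-e(\kappa,\ell)}$ balls of radius $(k+1)C_0r$.
\end{lemma}

\begin{proof}
Write $Q=u_Q+\rho[0,1]^k$ and $\psi(u)=\varphi(u_Q+\rho u)$. Then
\[ L(u)=\rho\,\delta_{1/r}(\Theta D\varphi)(u_Q+\rho u). \]
If $\beta=m+\alpha$, the matrix function $\Theta D\varphi$ is $C^{m-1,\alpha}$. On $Q$ it differs from its Taylor polynomial of degree $m-1$ by at most $C\rho^{\beta-1}$. Since $\|\delta_{1/r}\|=r^{-s}$, we obtain a polynomial matrix $R$ with
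\[ \|L-R\|\leq C\rho^\beta r^{-s}=Cc^\beta r^{\ell\beta-s}\leq Cc^\beta . \]
This gives \eqref{approx} if $c$ is small. If $\psi(u)\in S_\kappa$, then $\sigma_i(L(u))\lesssim\rho r^{-\kappa_i}\lesssim r^{\ell-\kappa_i}$ by Lemma~\ref{linear}(i). So Lemma~\ref{covering} applies to $\psi^{-1}(S_\kappa)$, with $J\lesssim r^{-e(\kappa,\ell)}$.
\end{proof}

We can now prove Theorem~\ref{comparison}, in the following more precise form.

\begin{restated}
Let $A\subset S_\kappa$ be nonempty. If $S$ is $C^1$, then \eqref{lower} holds. If $S$ is of class $\beta$, $\ell\geq s/\beta$, and $A$ is relatively compact in $S$, then
\begin{equation}\label{measure}
\Ha^{\ell t+e(\kappa,\ell)}(A)\lesssim\Ha^t_E(A)\qquad\text{for every }t>0 .
\end{equation}
In particular \eqref{upper} holds. For non-integer $\beta\in(1,s)$, the bound \eqref{upper} can fail for every $\ell<s/\beta$.
\end{restated}

\begin{proof}
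Let $e'=\sum_i(\ell-\kappa_i)_+$, and let $A_j$ be the set of $x\in A$ for which Lemma~\ref{easy} holds with $C(x)=j$. Then $A=\bigcup_jA_j$. If $\sigma>\dim_{cc}A$, we can cover $A_j$ by balls centred in $A_j$, with radii $r_\nu\leq1/j$ and with $\sum_\nu r_\nu^\sigma$ arbitrarily small. Applying Lemma~\ref{easy} to each of them gives $\Ha_E^{(\sigma+e')/\ell}(A_j)=0$. Hence $\ell\dim_EA\leq\sigma+e'$, and \eqref{lower} follows.

For \eqref{measure} we may assume that $A\subset\varphi(Q_0)$, with $\varphi$ and $Q_0$ as in Lemma~\ref{taylor}. Cover $\varphi^{-1}(A)$ by small dyadic subcubes of $Q_0$, with sides $\rho_\nu$, and define $r_\nu$ by $\rho_\nu=cr_\nu^\ell$. Write $e=e(\kappa,\ell)$. Lemma~\ref{taylor} produces a cover of $A$ by small balls, for which the sum of the radii to the power $\ell t+e$ is
\[ \lesssim\sum_\nu r_\nu^{-e}\,r_\nu^{\ell t+e}\lesssim\sum_\nu\rho_\nu^t . \]
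Taking the infimum over such covers gives \eqref{measure}. Since $S$ is $\sigma$-compact, letting $t$ decrease to $\dim_EA$ gives \eqref{upper}.

For the last assertion, Appendix~\ref{example} provides a submanifold of class $\beta$ and a set $A$ of points of type $(1,\dots,1)$ with $\dim_{cc}A\geq st/\beta$. Here $t=\dim_EA$ can be any number in $(0,k)$. For $\ell<s/\beta$, the right side of \eqref{upper} is $\ell t+k(1-\ell)_+\leq\max\{\ell t,k\}$. This is less than $st/\beta$ when $t$ is close to $k$.
\end{proof}

\begin{remark}
Suppose that $S$ is $C^{s-1,1}$, so that $\ell=1$ is allowed. Then \eqref{measure} with $t=k$ shows that $\{x\in S:\deg x\leq j\}$ has locally finite $\Ha^j$ measure, for every $j$. In particular
\[ \dim_{cc}(S\setminus S^*)\leq\deg S-1 . \]
Lemma~\ref{taylor} also shows that each compact subset of $S$ can be covered by $\lesssim r^{-\deg S}$ balls of radius $r$. So the upper box dimension of such a set is at most $\deg S$.
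\end{remark}

\section{An area formula at points of maximal degree}\label{secarea}

In this section $S$ is only $C^1$ unless stated otherwise, $N=\deg S$, and $\mu=|\tau^N|\vol$. Fix $x\in S^*$, write $P=P_x$, and let $f$ be the graphing function from Section~\ref{setup}. In the chart $\Psi_{x,r}$, the submanifold near $x$ is the graph of
\[ f_r=\delta_{1/r}\circ f\circ\delta_r . \]
Any given bounded subset of $P$ lies in the domain of $f_r$ once $r$ is small. For $C^{1,1}$ submanifolds of Carnot groups, the next lemma is essentially the blow-up theorem of \cite{MV}. A compactness argument removes the need for second derivatives.

\begin{lemma}\label{blowup}
The space $P$ is a subgroup of $\G_x$, and $f_r\to0$ locally uniformly on $P$ as $r\to0$.
\end{lemma}

\begin{proof}
The matrix $T_x(z)-I$ sends each layer into the sum of the higher layers, and $\pi$ preserves the layers. So $\pi T_x(z)|_P$ is invertible, and $T_x(z)P$ is the graph of a linear map $\Lambda(z):P\to P^\perp$. This map is smooth in $z$, and $\Lambda(0)=0$.

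By \eqref{chain}, the tangent plane to the graph of $f_r$ at a point $z$ is $T_{x,r}(z)\delta_{1/r}\Theta(T_qS)$, where $q=\Psi_{x,r}(z)$. By (F1) and Lemma~\ref{linear}(iii),
\begin{equation}\label{ode}
Df_r(y)=\Lambda(y,f_r(y))+o(1)\qquad\text{as }r\to0,
\end{equation}
uniformly over those $y$ for which $(y,f_r(y))$ lies in a fixed bounded set.

Choose $\eta>0$ with $\|\Lambda\|\leq1/2$ on $U_{2\eta}$. Since $f_r(0)=0$, integrating \eqref{ode} along rays shows that for small $r$ we have $|f_r|\leq\eta$ and $\|Df_r\|\leq1$ on $\{|y|\leq\eta\}$. A subsequence therefore converges uniformly there to a map $f_0$. By \eqref{ode}, $f_0$ is $C^1$ and $Df_0=\Lambda(y,f_0)$, so $f_0$ is smooth. Its graph is an integral manifold, through the identity, of the $k$-dimensional left invariant distribution generated by $P$. Brackets of vector fields tangent to a smooth submanifold are tangent to it. Hence $P$ is a subalgebra, and so a subgroup in exponential coordinates.

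It follows that $T_x(y)P=P$ for $y\in P$, that is, $\Lambda(y,0)=0$. Now let $y$ range over a bounded set, and put $h(\theta)=f_r(\theta y)$ for $0\leq\theta\leq1$. As long as $|h|\leq1$, \eqref{ode} gives $|h'|\leq C|h|+o(1)$. Since $h(0)=0$, Gronwall's inequality shows that $h=o(1)$ on all of $[0,1]$.
\end{proof}

Lebesgue measure is a Haar measure on the subgroup $P$. Hence $0<c_{\Sp}(x)\leq c_{\Ha}(x)<\infty$.

\begin{theorem}\label{C1area}
If $S$ is $C^1$, then \eqref{area} holds for every Borel set $A\subset S^*$.
\end{theorem}

\begin{proof}
We regard $\mu$ as a Radon measure on an open subset of $M$ in which $S$ is closed. By Lemma~\ref{density}, it is enough to show that the two densities of $\mu$ defined in Appendix~\ref{appdensity} are equal to $c_{\Ha}(x)$ and $c_{\Sp}(x)$ at each $x\in S^*$.

For a bounded Borel set $F\subset P$, let
\[ \Gamma_r(F)=\Psi_{x,r}\big(\{(y,f_r(y)):y\in F\}\big)\subset S . \]
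The image of this set in the graph chart is $\delta_rF$. In that chart $\mu$ has a continuous density, whose value at $0$ is $1$ by Lemma~\ref{linear}(ii). Thus
\begin{equation}\label{mass}
\mu(\Gamma_r(F))=(1+o(1))\,r^N|F|,
\end{equation}
uniformly for $F$ contained in a fixed bounded set.

Let $E\ni x$ be a closed set of small diameter $r$. By (F2), $E\cap S=\Gamma_r(F)$ with $F\subset U_{C_0}$. By Lemma~\ref{blowup} and (F3), $\diam_{d_x}F\leq1+o(1)$. After a dilation this gives $|F|\leq(1+o(1))c_{\Ha}(x)$, and so $\mu(E)\leq(1+o(1))c_{\Ha}(x)r^N$ by \eqref{mass}. If instead $E\ni x$ is a ball of radius $r/2$, then $F$ lies in a $d_x$-ball of radius $1/2+o(1)$, and we obtain the same bound with $c_{\Sp}(x)$.

Conversely, let $F\subset P$ be nonempty and compact, with $\diam_{d_x}F\leq1$. After a left translation in $P$ we may assume that $0\in F$. Then $\Gamma_r(F)$ contains $x$, has diameter at most $(1+o(1))r$, and satisfies \eqref{mass}. So the first density is at least $|F|$. Similarly, let $F=P\cap B_{d_x}(z,1/2)$ be nonempty, and translate by an element of $P$ so that $0\in F$. Then $\Gamma_r(F)$ lies in a ball of radius $(1/2+o(1))r$ about $\Psi_{x,r}(z)$, and this ball contains $x$. So the second density is at least $|F|$. Taking suprema finishes the proof.
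\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ell=\max\{1,s/\beta\}$. The assumption $\beta>sk/(k+1)$ says that $k(\ell-1)<1$. If $\kappa$ is the type of a point of $S\setminus S^*$, then
\[ \ell k+e(\kappa,\ell)=\sum_{i=1}^k\max\{\kappa_i,\ell\}\leq N-1+k(\ell-1)<N . \]
There are finitely many types, so \eqref{upper} gives $\dim_{cc}(S\setminus S^*)<N$. This proves \eqref{negligible}, and also that $\Sp^N(S\setminus S^*)=0$. Theorem~\ref{C1area} now gives \eqref{area} on all of $S$. The integrands in \eqref{area} are positive and finite on the nonempty open set $S^*$. Hence $\Ha^N$ is nonzero and $\sigma$-finite on $S$, which proves \eqref{gromov}.

Now suppose that $1<\beta<sk/(k+s-1)$. Increasing $\beta$ slightly, we may assume that it is not an integer. Choose $t<k$ with $st/\beta>k+s-1$. The submanifold of Appendix~\ref{example} has degree $k+s-1$, and it satisfies
\[ \dim_{cc}(S\setminus S^*)\geq st/\beta>\deg S . \]
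So \eqref{gromov}, \eqref{negligible} and \eqref{area} fail.
\end{proof}

\section{Open questions}

\subsection*{Sharp regularity in a fixed dimension}
For $s\geq3$ and fixed $k$, Theorem~\ref{main} says nothing about \eqref{negligible} when $\frac{sk}{k+s-1}\leq\beta\leq\frac{sk}{k+1}$. The result of \cite{KM} on curves suggests that the upper threshold can be lowered. Lemma~\ref{taylor} approximates all entries of $\Theta D\varphi$ to the accuracy required by the top layer, and it makes no use of the relations that the brackets impose between them.

\subsection*{Sharp comparison for other types}
For points of type $(1,\dots,1)$, Appendix~\ref{example} shows that \eqref{upper} is attained. For which types and which groups is the same true when $\beta<s$?

\subsection*{Manifolds which are not equiregular}
The right coset spaces of \cite{HHR} include the Grushin plane, which is not equiregular. There \eqref{gromov} must be modified: a line crossing the singular set has one point of degree two but has dimension one. Ghezzi and Jean \cite{GJ} treat the case where a suitable stratification exists. It would be interesting to have a version of Theorem~\ref{comparison} which needs no stratification.

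\appendix

\section{A density result}\label{appdensity}

The following lemma is due to Federer \cite[2.10.17--2.10.18]{Federer}, and in this form to Magnani \cite{Mag15}. We include the short proof to match our normalizations.

We treat two cases together. In the first, the \emph{admissible} sets are the closed sets, $\zeta(E)=\diam E$, and $\nu=\Ha^N$. In the second, they are the closed balls, $\zeta(B(p,r))=2r$, and $\nu=\Sp^N$. Let $\mu$ be a non-atomic Radon measure on an open subset of $M$. Its \emph{density} at $x$ is $\vartheta(x)=\lim_{\delta\to0}\vartheta_\delta(x)$, where
\[ \vartheta_\delta(x)=\sup\Big\{\frac{\mu(E)}{\zeta(E)^N}:x\in E,\ E\text{ admissible},\ 0<\zeta(E)<\delta\Big\}. \]

\begin{lemma}\label{density}
The function $\vartheta$ is Borel. If $0<\vartheta<\infty$ on a Borel set $A$, then $\nu(A)=\int_A\vartheta^{-1}\,d\mu$.
\end{lemma}

\begin{proof}
Slightly enlarging $E$ shows that $\vartheta_\delta$ is lower semicontinuous, so $\vartheta$ is Borel. By splitting $A$ according to the value of $\vartheta$, it suffices to prove two statements for relatively compact $A$: if $\vartheta<a$ on $A$ then $\mu(A)\leq a\nu(A)$, and if $\vartheta>a$ on $A$ then $\mu(A)\geq a\nu(A)$.

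In the first case, the sets $A\cap\{\vartheta_\delta<a\}$ increase to $A$ as $\delta\to0$. Each has $\mu$-measure at most $a\nu(A)$, by the definition of $\nu$.

In the second case, let $V\supset A$ be open with $\mu(V)<\infty$. Consider the admissible sets $E\subset V$ with $0<\zeta(E)<\delta$ and $\mu(E)>a\zeta(E)^N$. The basic covering theorem gives a disjoint subfamily $\{E_i\}$ such that every $E$ in the family meets some $E_i$ with $\zeta(E)\leq2\zeta(E_i)$. We have $\sum_i\zeta(E_i)^N\leq\mu(V)/a$. A point of $A\setminus(E_1\cup\dots\cup E_j)$ lies in a member of the family disjoint from $E_1,\dots,E_j$. It therefore lies in a ball of radius $3\zeta(E_i)$ about a fixed point of $E_i$, for some $i>j$. This gives a cover of $A$ by admissible sets with $\zeta\leq6\delta$, for which the sum of $\zeta^N$ is at most
\[ \sum_{i\leq j}\zeta(E_i)^N+6^N\sum_{i>j}\zeta(E_i)^N . \]
Letting $j\to\infty$ and then $\delta\to0$ gives $\nu(A)\leq\mu(V)/a$. Outer regularity of $\mu$ finishes the proof.
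\end{proof}

\section{Construction of a submanifold whose dimension exceeds its degree}\label{example}

Given a non-integer $\beta\in(1,s)$ and $t\in(0,k)$, we construct a $k$-dimensional submanifold $S$ of class $\beta$ in a Carnot group of step $s$, and a set $A\subset S$ of points of type $(1,\dots,1)$, such that
\[ \deg S=k+s-1,\qquad\dim_EA=t,\qquad\dim_{cc}A\geq st/\beta . \]
The construction adapts Kaufman's map of rank one from a cube onto a square \cite{Kaufman}.

Define $\lambda\in(0,1/2)$ by $2^k\lambda^t=1$, and put $\eta=(1-2\lambda)/2$. Let $\chi:\R^k\to[0,1]$ be smooth, equal to $1$ on $[-\eta/2,1+\eta/2]^k$, and supported in $(-\eta,1+\eta)^k$. For a word $\mathbf i=(i_1,\dots,i_j)$ with letters in $\{0,1\}^k$, put
\[ u_{\mathbf i}=(1-\lambda)\sum_{h=1}^j\lambda^{h-1}i_h,\qquad\chi_{\mathbf i}(u)=\chi\big(\lambda^{-j}(u-u_{\mathbf i})\big). \]
The cubes $u_{\mathbf i}+[0,\lambda^j]^k$ define a Cantor set $\mathcal C$ of Euclidean dimension $t$. Since $2\lambda\eta<1-2\lambda$ and $\lambda\eta<\eta/2$, the functions $\chi_{\mathbf i}$ of a given generation have disjoint supports, and each is supported in the interior of the set where its parent equals $1$. Define $g:\R^k\to\R^k$ by
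\[ g=\sum_{j\geq1}g_j,\qquad g_j=\lambda^{\beta j}\sum_{\mathbf i=(i_1,\dots,i_j)}\chi_{\mathbf i}\,i_j . \]

Write $\beta=m+\alpha$, where $0<\alpha<1$. We have $\|D^hg_j\|_\infty\lesssim_h\lambda^{(\beta-h)j}$. So $g$ is $C^m$, and
\[ |D^mg(u)-D^mg(u')|\lesssim\sum_j\min\{\lambda^{\alpha j},\lambda^{(\alpha-1)j}|u-u'|\}\lesssim|u-u'|^\alpha . \]
Thus $g$ is of class $\beta$. At any point at most one $\chi_{\mathbf i}$ has nonzero derivative, and at points of $\mathcal C$ none does. Hence $\rank Dg\leq1$ everywhere, and $Dg=0$ on $\mathcal C$. The point of $\mathcal C$ with address $(i_1,i_2,\dots)$ is mapped to $\sum_j\lambda^{\beta j}i_j$. So $g(\mathcal C)$ is a Cantor set with ratio $\lambda^\beta$, and $\dim_Eg(\mathcal C)=t/\beta$.

Let $\mathbb F$ be any Carnot group of step $s$, and let $Z$ be a one-parameter subgroup in its top layer. The Carnot group $\R^k\times\mathbb F^k$ contains the abelian homogeneous subgroup $\R^k\times Z^k\cong\R^k\times\R^k$, on which
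\[ d_{cc}((u,z),(u',z'))\sim|u-u'|+|z-z'|^{1/s}. \]
Let $S$ be the graph of $g$ in this subgroup, and let $A$ be the part of $S$ above $\mathcal C$. For $1\leq j<s$, a tangent vector $(v,Dg\,v)$ lies in $\D^j$ exactly when $Dg\,v=0$. The degree at $(u,g(u))$ is therefore $k+(s-1)\rank Dg(u)$. It follows that $\deg S=k+s-1$, and that every point of $A$ has type $(1,\dots,1)$. In particular $A\subset S\setminus S^*$. Finally $\dim_EA=t$, and projecting to the second factor gives
\[ \dim_{cc}A\geq s\dim_Eg(\mathcal C)=st/\beta . \]

\begin{thebibliography}{99}

\bibitem{Balogh} Z.~M. Balogh, Size of characteristic sets and functions with prescribed gradient, \emph{J. Reine Angew. Math.} 564 (2003), 63--83.

\bibitem{BRSC} Z.~M. Balogh, M.~Rickly and F.~Serra Cassano, Comparison of Hausdorff measures with respect to the Euclidean and the Heisenberg metric, \emph{Publ. Mat.} 47 (2003), 237--259.

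\bibitem{BTW} Z.~M. Balogh, J.~T. Tyson and B.~Warhurst, Sub-Riemannian vs.\ Euclidean dimension comparison and fractal geometry on Carnot groups, \emph{Adv. Math.} 220 (2009), 560--619.

\bibitem{Bellaiche} A.~Bella\"iche, The tangent space in sub-Riemannian geometry, in \emph{Sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem{CM} F.~Corni and V.~Magnani, A minimal regularity for the area formula in the Engel group, preprint.

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{GJ} R.~Ghezzi and F.~Jean, Hausdorff volume in non equiregular sub-Riemannian manifolds, \emph{Nonlinear Anal.} 126 (2015), 345--377.

\bibitem{Gromov} M.~Gromov, Carnot--Carath\'eodory spaces seen from within, in \emph{Sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

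\bibitem{HHR} T.~L.~J. Harris, C.~N.~Y. Huynh and F.~Rom\'an-Garc\'ia, Dimension distortion by right coset projections in the Heisenberg group, \emph{J. Fractal Geom.} 8 (2021), 305--346.

\bibitem{Jean} F.~Jean, \emph{Control of nonholonomic systems: from sub-Riemannian geometry to motion planning}, Springer, 2014.

\bibitem{Kaufman} R.~Kaufman, A singular map of a cube onto a square, \emph{J. Differential Geom.} 14 (1979), 593--594.

\bibitem{KM} R.~Korte and V.~Magnani, Measure of curves in graded groups, \emph{Illinois J. Math.} 56 (2012), 353--366.

\bibitem{LDM} E.~Le Donne and V.~Magnani, Measure of submanifolds in the Engel group, \emph{Rev. Mat. Iberoam.} 26 (2010), 333--346.

\bibitem{Mag06} V.~Magnani, Characteristic points, rectifiability and perimeter measure on stratified groups, \emph{J. Eur. Math. Soc.} 8 (2006), 585--609.

\bibitem{Mag10} V.~Magnani, Blow-up estimates at horizontal points and applications, \emph{J. Geom. Anal.} 20 (2010), 705--722.

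\bibitem{Mag15} V.~Magnani, On a measure-theoretic area formula, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 145 (2015), 885--891.

\bibitem{Mag19} V.~Magnani, Towards a theory of area in homogeneous groups, \emph{Calc. Var. Partial Differential Equations} 58 (2019), Paper No.~91.

\bibitem{MTV} V.~Magnani, J.~T. Tyson and D.~Vittone, On transversal submanifolds and their measure, \emph{J. Anal. Math.} 125 (2015), 319--351.

\bibitem{MV} V.~Magnani and D.~Vittone, An intrinsic measure for submanifolds in stratified groups, \emph{J. Reine Angew. Math.} 619 (2008), 203--232.

\bibitem{Mitchell} J.~Mitchell, On Carnot--Carath\'eodory metrics, \emph{J. Differential Geom.} 21 (1985), 35--45.

\bibitem{NSW} A.~Nagel, E.~M. Stein and S.~Wainger, Balls and metrics defined by vector fields I: Basic properties, \emph{Acta Math.} 155 (1985), 103--147.

\bibitem{Yomdin} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983), 495--515.

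\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
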